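\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true]{hyperref}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofof}[1]{\begin{proof}[Proof of #1]}{\end{proof}}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
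\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Root numbers and periods of Frobenius twists]{Root numbers of abelian varieties and the periods of their Frobenius twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over a local field of characteristic $p$, with a polarisation of degree prime to $p$; every
isogeny class contains one. We prove that the root number of $A$ is $(-1)^s$, where $s$ is the $p$-adic valuation of the
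ratio of the periods of $A^{(p)}$ and $A^{(p^2)}$. The dimension, the prime $p$ and the reduction type are arbitrary.
For elliptic curves in characteristic $2$ this proves an identity conjectured by Shukla. Through the field of norms we
obtain the same formula over $p$-adic fields, with the Frobenius twists replaced by high layers of a ramified
$\Z_p$-extension. As an application, the parity of the Artin conductor is expressed by the $p$-parts of two N\'eron
component groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $A$ be an abelian variety over a non-archimedean local field $F$. Its root number $w(A/F)=\pm1$ is the local
contribution to the sign of the functional equation, and so to the predicted parity of the Mordell--Weil rank. It is
defined by the local constants of Deligne and Langlands \cite{De1}, whose construction goes through Brauer induction
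and says little about the geometry of $A$. Explicit formulas exist for elliptic curves \cite{Ro2,Ko,DD1}, for tame
reduction \cite{Bi}, and for many abelian varieties with real multiplication \cite{Me}. The main obstacle in general is
wild, potentially good reduction.

The proofs of parity theorems by isogenies suggest that $w(A/F)$ should be visible in the volumes of $A(F)$ and of an
isogenous variety. In characteristic $0$ such identities are known for elliptic curves with a rational isogeny of prime
degree \cite{DD1,Ce1}, and in higher dimension under hypotheses on the isogeny and on the reduction \cite{CFKS,Ge}. In
characteristic $p$ there is always an isogeny at hand, the Frobenius. Trihan and Wuthrich \cite{TW} proved the resulting
identity for elliptic curves when $p>3$. Shukla \cite{Sh} formulated it for ordinary elliptic curves when $p=2$, and
proved it for semistable and potentially multiplicative reduction and for two further families. He showed that the
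remaining, wild, case would follow from a preprint of Carmeli and Feng \cite{CF}. In this article we prove such an
identity in every dimension, for every $p$ and for every reduction type, and we transfer it to $p$-adic fields, where no
isogeny is then required.

\subsection{Setting and main result}
Let the residue field of $F$ have $q=p^f$ elements. For a non-zero invariant differential $\omega$ of top degree on $A$,
the \emph{period} of $A$ is the positive rational number
\[
\Omega(A/F,\omega)=\int_{A(F)}|\omega| .
\]
If $F$ has characteristic $p$, let $(A_m,\omega_m)$ be the base change of $(A,\omega)$ along $x\mapsto x^{p^m}$, so that
$A_m=A^{(p^m)}$, and put $\Omega_m=\Omega(A_m/F,\omega_m)$.

\begin{theorem}\label{thm:main}
Let $F$ be a local field of characteristic $p$ and $A/F$ an abelian variety with a polarisation of degree prime to $p$.
Then
\[
w(A/F)=(-1)^{\ord_p(\Omega_m/\Omega_{m+1})}
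\]
for every $m\geq1$, and also for $m=0$ if $p$ is odd.
\end{theorem}

Every abelian variety over $F$ is isogenous to one with such a polarisation (Lemma~\ref{lem:pol}). Thus the theorem
computes the root numbers of all abelian varieties over $F$.

The formula involves only N\'eron models. Let $\cA_m$ be the N\'eron model of $A_m$, let $c(A_m)$ be its Tamagawa number,
and let $\gamma_m$ be the length of the cokernel of $\Lie(\cA_m)^{(p)}\to\Lie(\cA_{m+1})$. By \eqref{eq:period} below,
the theorem says that
\begin{equation}\label{eq:neron}
w(A/F)=(-1)^{\ord_p(c(A_{m+1})/c(A_m))+f\gamma_m}.
\end{equation}

\subsection{The idea of the proof}
The root number does not change when $A$ is replaced by a Frobenius twist. We first show, by a local argument, that the
right-hand side does not change either. For ordinary $A$ the group scheme $A_1[p]$ splits into an \'etale and a
multiplicative part, and the Kummer image is a Lagrangian subspace of its cohomology. Such a subspace defines a
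skew-symmetric form, and the rank of this form is the difference between the dimensions of the cokernels of two
consecutive Verschiebungen. Other $A$ are reached by continuity.

We may then let $m$ tend to infinity. If $A$ has potentially good reduction, a subsequence of the $A_m$ converges in
moduli to an isotrivial abelian variety $A^\flat$ with the same Galois representation, and periods are locally constant.
The variety $A^\flat$ is given by a finite Galois extension and an abelian variety over a finite field. By the theorem
of Katz and Gabber it extends to the projective line with only one further bad place, which is tame. The Birch and
Swinnerton-Dyer conjecture is known for isotrivial abelian varieties, and it transports the formula from the tame
place, where both sides can be computed, to the wild one. Rigid uniformisation removes the assumption of potentially
good reduction.

\subsection{The Verschiebung form}
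Suppose that $A$ is ordinary. The Verschiebung $V\colon A_1\to A$ is then \'etale. Write $V^*\omega=H\omega_1$, so that
$H\in F^\times$ is the Hasse invariant, and put
\[
z(A)=\dim_{\F_p}\coker\bigl(A_1(F)\xrightarrow{V}A(F)\bigr)-\dim_{\F_p}\ker\bigl(A_1(F)\xrightarrow{V}A(F)\bigr).
\]
For odd $p$ put $e(A)=f\,v(H)\bmod2$, where $v$ is the normalised valuation. For $p=2$ let $e(A)\in\Z/2$ be the symbol
of Definition~\ref{def:e}; it is the invariant of a cup product formed from the canonical theta characteristic of $A$.

\begin{theorem}\label{thm:V}
In the situation of Theorem~\ref{thm:main}, if $A$ is ordinary then $w(A/F)=(-1)^{z(A)+e(A)}$. In particular, let
$p=2$, let $A\colon y^2+xy=x^3+a_2x^2+b$ be any ordinary elliptic curve over $F$, and let $D(A)\subseteq H^1(F,\Z/2)$ be
the image of the Kummer map of $V$. Then
\[
w(A/F)=(-1)^{\dim D(A)-1+[a_2,b)_F},
\]
where $[\ ,\ )_F$ is the Artin--Schreier symbol.
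\end{theorem}

The last identity is the one conjectured in \cite{Sh}. For elliptic curves and $p>3$ the theorem is the formula of
\cite{TW}.

\subsection{\texorpdfstring{$p$}{p}-adic fields}
The period $\Omega_m$ is also the period of $A$ over $F^{1/p^m}$. In this form Theorem~\ref{thm:main} has an analogue in
characteristic $0$.

\begin{theorem}\label{thm:padic}
Let $F$ be a finite extension of $\Q_p$ and $A/F$ an abelian variety with a polarisation of degree prime to $p$. Let
$F=F_0\subset F_1\subset\cdots$ be the layers of a totally ramified $\Z_p$-extension. Then for all sufficiently large $n$
\[
w(A/F_n)=(-1)^{\ord_p(\Omega(A/F_n,\omega)/\Omega(A/F_{n+1},\omega))}.
\]
If $p$ is odd, the left-hand side equals $w(A/F)$.
\end{theorem}

\subsection{Conductors and component groups}
Let $a(A)$ be the conductor exponent of $A$ and $\Phi(A)$ the geometric component group of its N\'eron model.

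\begin{corollary}\label{cor:cond}
Let $A/F$ have a polarisation of degree prime to $p$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $F$ has characteristic $p$ \textup{(}$p=2$ is allowed\textup{)}, then
\[
a(A)\equiv\ord_p|\Phi(A)|+\ord_p|\Phi(A^{(p)})|\pmod2 .
\]
\item In the situation of Theorem~\ref{thm:padic}, let $p$ be odd and let $F'/F$ be the unramified quadratic extension.
Then $a(A)\equiv\ord_pc(A/F'F_n)+\ord_pc(A/F'F_{n+1})\pmod2$ for all sufficiently large $n$.
\end{enumerate}
\end{corollary}

For potentially good reduction $a(A)$ has the parity of the Swan conductor. An odd Swan conductor therefore forces
$p$-torsion in a component group, and it prevents the Tamagawa numbers in (b) from ever stabilising. Fluctuating
Tamagawa numbers of elliptic curves in wild towers were observed in \cite{DD2}.

\subsection{What is new, and relation to earlier work}
To our knowledge Theorems~\ref{thm:main}--\ref{thm:padic} and Corollary~\ref{cor:cond} are new for wild reduction in
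dimension greater than one, and Theorem~\ref{thm:V} is new as an unconditional statement for elliptic curves in
characteristic $2$. The global parity theorem of Trihan and Yasuda \cite{TY} controls only the product of the root
numbers over all places; we use neither it nor \cite{CF}.

Several tools are borrowed. Iterating Frobenius to contract a disc to its centre is Dwork's trick. Deducing a local
identity from a global one follows \cite{DD1,TW}, and the use of the covers of \cite{Ka} for local constants goes back
to \cite{La}. The case $p=2$ of \S\ref{sec:pairing} uses the quadratic forms of Poonen and Rains \cite{PR} and is a local
analogue of the argument of Poonen and Stoll \cite{PS}. Tame root numbers were computed in \cite{Bi}, and the toric
contribution in \cite{Sa}. Lemma~\ref{lem:cong} is a version for volumes of the congruences of N\'eron models of Chai
and Yu \cite{CY,Ch}. Root number identities were moved between characteristics, in the opposite direction, in \cite{CI}.

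\subsection{Organisation}
Section~\ref{sec:pairing} proves the independence of $m$. Section~\ref{sec:good} treats potentially good reduction, and
\S\ref{sec:toric} completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:V}. Theorem~\ref{thm:padic} is proved in
\S\ref{sec:padic}, and Corollary~\ref{cor:cond} in \S\ref{sec:examples}, which also contains examples.
Appendix~\ref{app:alt} checks the alternating property of the Cassels--Tate pairing on $p$-primary parts; it is used only
in \S\ref{subsec:iso}.

\section{Notation and conventions}\label{sec:notation}
Throughout, $F$ is a non-archimedean local field with ring of integers $\cO_F$, residue field $k$ of order $q=p^f$,
normalised valuation $v$ and absolute value $|x|=q^{-v(x)}$. Haar measure gives $\cO_F$ volume $1$. Periods over a
finite extension of $F$ are formed with the normalisations of that extension. The dimension of $A$ is $g$, and
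$\lambda\colon A\to A^\vee$ is a polarisation of degree prime to $p$. A line bundle $\Theta$ on $A$ defines
$\phi_\Theta\colon A\to A^\vee$. Cohomology of group schemes is flat cohomology.

In characteristic $p$ a subscript $m$ on a variety, a form, a polarisation or a line bundle denotes its $m$-th Frobenius
twist. We write $\Fr\colon A_m\to A_{m+1}$ and $V\colon A_{m+1}\to A_m$ for the Frobenius and the Verschiebung. Both
composites are $p$, and the dual of $V$ is the Frobenius of the dual variety.

The root number $w(A/F)$ is that of the Weil--Deligne representation on $H^1(A,\Q_\ell)$. Twisted by a real power of
$|\cdot|$, which does not affect root numbers, this representation is symplectic. Hence $w(A/F)$ does not depend on the
additive character.

\section{Preliminaries}\label{sec:prelim}

\subsection{Periods}
Let $\cA$ be the N\'eron model of $A$ and $\omega^\circ$ a N\'eron differential. Every fibre of $A(F)\to\cA(k)$ has
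volume $q^{-g}$ for $|\omega^\circ|$, so
\begin{equation}\label{eq:period}
\Omega(A/F,\omega)=c(A)\cdot|\omega/\omega^\circ|\cdot q^{-g}\,|\cA^0(k)| .
\end{equation}
The factor $q^{-g}|\cA^0(k)|$ is the inverse of the value at $s=1$ of the local $L$-factor. In particular it is
invariant under isogeny.

\begin{lemma}\label{lem:const}
Let $\mathcal B\to S$ be an abelian scheme over a smooth $F$-variety, and $\omega$ a nowhere vanishing relative invariant
form of top degree. Then $x\mapsto\Omega(\mathcal B_x/F,\omega_x)$ is locally constant on $S(F)$.
\end{lemma}

\begin{proof}
The map $\mathcal B(F)\to S(F)$ is a proper submersion of $F$-analytic manifolds. The preimage of a small neighbourhood
$W$ of a point is therefore a finite disjoint union of charts $W\times(\text{ball})$ on which $|\omega|$ has constant
density.
\end{proof}

\subsection{Polarisations}
In this subsection $K$ is any field of characteristic $p$.

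\begin{lemma}\label{lem:pol}
Every abelian variety over $K$ is isogenous to one with a polarisation of degree prime to $p$.
\end{lemma}

\begin{proof}
Suppose first that $K$ is perfect, and let $\mu$ be a polarisation of $A$ whose degree is divisible by $p$. The
multiplicative part of $(\ker\mu)[p^\infty]$ is isotropic for the commutator pairing, since a connected group has no
non-zero map to an \'etale one. If it is zero, then by self-duality $(\ker\mu)[p^\infty]$ is connected with connected
dual, so it contains $\alpha_p$; and a subgroup of prime order is isotropic. The polarisation descends uniquely to the
quotient by an isotropic subgroup (see \cite[\S23]{Mu} for the last two assertions), and we conclude by induction on the
degree. In general the construction takes place over some $K^{1/p^m}$, and Frobenius carries it to an abelian variety
over $K$ isogenous to $A_m$.
\end{proof}

Let $\cL$ be the pull-back of the Poincar\'e bundle by $(1,\lambda)$. It is symmetric and $\phi_\cL=2\lambda$. The next
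lemma recalls the canonical theta characteristic in characteristic $2$.

\begin{lemma}\label{lem:theta}
Let $p=2$, and let $\cT(A)$ be the fibre of $V^*\colon\Pic_A\to\Pic_{A_1}$ over $\cL_1$. Then $\cT(A)$ is a torsor under
$\ker(\Fr\colon A^\vee\to A_1^\vee)$. The torsor $\cT(A_1)$ has a $K$-point $\Theta_1$, and $\phi_{\Theta_1}=\lambda_1$,
$\Fr^*\Theta_1\simeq\cL$.
\end{lemma}

\begin{proof}
We have $V^\vee\lambda V=\Fr\,\lambda V=2\lambda_1$. So $\cT(A)$ lies in the component of $\Pic_A$ on which
$\phi_\Theta=\lambda$, and $V^*$ maps this component onto that of $\cL_1$, equivariantly for the isogeny $V^\vee=\Fr$.
This is the first assertion. The relative Frobenius $\cT(A)\to\cT(A)_1=\cT(A_1)$ is invariant under $\ker\Fr$, so it
factors through a $K$-point $\Theta_1$. This point is the twist of the unique geometric point $\Theta$ of $\cT(A)$. By
uniqueness $\Theta$ is symmetric, so $\cL\simeq\Theta\otimes[-1]^*\Theta\simeq\Theta^{\otimes2}\simeq\Fr^*\Theta_1$.
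\end{proof}

\subsection{Root numbers}
We use the following properties of local constants; see \cite{De1}, \cite[\S3]{Ta}, \cite{Ro}. Fix an additive character
$\psi$ whose largest trivial ideal is $\cO_F$, and a uniformiser $\pi$.

\begin{fact}\label{fact:w}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item Root numbers are additive, and $w(\rho\oplus\rho^\vee)=(\det\rho)(-1)$.
\item Root numbers are unchanged by induction from an unramified extension, on which $\psi\circ\Tr$ is used.
\item A tamely ramified unitary character $\chi$ that is not unramified has
\[
w(\chi)=\chi(\pi)\,q^{-1/2}\sum_{x\in k^\times}\chi(x)^{-1}\psi(x/\pi).
\]
\item If $F'/F$ is cyclic of odd degree, then $w(A/F')=w(A/F)$. If $F'/F$ is unramified quadratic, then
$w(A/F')=(-1)^{a(A)}$.
\end{enumerate}
\end{fact}

Part (d) follows from inductivity together with (a), respectively with the formula for unramified twists; compare
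\cite[\S4]{Ce2}.

\section{A pairing on the cokernel of the Verschiebung}\label{sec:pairing}

In this section and the next, $F$ has characteristic $p$. Call $m\geq0$ \emph{admissible} if $m\geq1$ or $p$ is odd, and
for such $m$ put
\[
s_m(A)=\ord_p(\Omega_m/\Omega_{m+1})\bmod2 .
\]
Multiplying $\omega$ by $u$ multiplies the ratio by $|u|^{p^m-p^{m+1}}$, which is a square. So $s_m(A)$ does not depend
on $\omega$.

\subsection{Ordinary abelian varieties}
Let $A$ be ordinary. The \'etale map $V\colon A_{m+1}\to A_m$ satisfies $V^*\omega_m=H^{p^m}\omega_{m+1}$, and the
change of variables formula gives
\begin{equation}\label{eq:z}
\Omega_m/\Omega_{m+1}=p^{z(A_m)}\,|H|^{p^m}.
\end{equation}

Put $N=\ker(V\colon A_1\to A)$ and $M=\ker(\Fr\colon A_1\to A_2)$. These are \'etale and multiplicative respectively, of
order $p^g$, so $A_1[p]=N\times M$. The Weil pairing of $\lambda_1$ on $A_1[p]$ is perfect and alternating. It vanishes
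on $N\times N$ and on $M\times M$, because $\mu_p$ is infinitesimal and $M$ has \'etale dual. Hence it identifies $M$
with the Cartier dual of $N$. Put
\[
X=H^1(F,N),\qquad Y=H^1(F,M),\qquad x\cdot y=\inv(x\cup y)\in\F_p\quad(x\in X,\ y\in Y).
\]
The Kummer map $\delta=(\delta_N,\delta_M)\colon A_1(F)\to X\oplus Y$ of multiplication by $p$ has kernel $pA_1(F)$. Under
the isomorphisms $\Fr\colon N\simeq\ker(V\colon A_2\to A_1)$ and $V\colon M\simeq\ker(\Fr\colon A\to A_1)$, its components
are the Kummer maps of $V\colon A_2\to A_1$ and of $\Fr\colon A\to A_1$. Let $\cK$ be the image of $\delta$.

\begin{fact}\label{fact:PR}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\cK$ is its own annihilator for the cup product $((x,y),(x',y'))\mapsto x\cdot y'+x'\cdot y$
\cite[III, Thms.~6.10, 7.8]{Mi}, \cite[\S4]{PR}.
\item Let $p=2$, and let $Q\colon X\oplus Y\to\operatorname{Br}F\simeq\Q/\Z$ be the connecting map of the theta group of
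$\cL_1$, restricted to $A_1[2]$. Then $Q$ is a quadratic form whose bilinear form is the cup product, and $Q$ vanishes
on $\cK$ \cite[\S4]{PR}.
\end{enumerate}
\end{fact}

Let $D$ be the projection of $\cK$ to $X$, and $D^0=\cK\cap X$. Then
\[
D\simeq A_1(F)/VA_2(F),\qquad D^0\simeq\Fr A(F)/pA_1(F)\simeq A(F)/VA_1(F),
\]
the last step because $\Fr$ is injective on $F$-points. Both groups are finite, as $V$ is \'etale. The two Verschiebungen
have isomorphic kernels, so
\begin{equation}\label{eq:DD}
\dim D/D^0=z(A_1)-z(A).
\end{equation}

\begin{lemma}\label{lem:beta}
For $x,x'\in D$ choose $y'$ with $(x',y')\in\cK$ and put $\beta(x,x')=x\cdot y'$. Then $\beta$ is a skew-symmetric
bilinear form on $D$ with radical $D^0$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:PR}(a), $\cK\cap Y$ is the annihilator of $D$ in $Y$. So $\beta$ is well defined, and it is
skew-symmetric because $\cK$ is isotropic. The element $x'$ is in the radical exactly when $y'\in\cK$, that is, when
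$(x',0)\in\cK$.
\end{proof}

Now let $p=2$. The kernel of $\Fr=V^\vee$ on $A^\vee$ is the Cartier dual of $N$, so the torsor $\cT(A)$ has a class
$\theta\in Y$.

\begin{lemma}\label{lem:char}
One has $\beta(x,x)=x\cdot\theta$ for all $x\in D$, and there is $P\in A_1(F)$ with $\delta_M(P)=\theta$.
\end{lemma}

\begin{proof}
The restrictions of the theta group of $\cL_1$ to $N$ and to $M$ are commutative extensions by $\Gm$. Their splittings
correspond to the descents of $\cL_1$ along $V$ and along $\Fr$ \cite[\S23]{Mu}. By Lemma~\ref{lem:theta} applied to
$A_1$, the bundle $\cL_1$ descends along $\Fr$, so $Q$ vanishes on $Y$. The splittings over $N$ form the torsor $\cT(A)$.
The connecting map of a commutative extension of $N$ by $\Gm$ is the cup product with its torsor of splittings, so
$Q(x)=x\cdot\theta$ for $x\in X$. For $(x,y)\in\cK$ we get $0=Q(x,y)=x\cdot\theta+x\cdot y$, the first assertion.

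It follows that $x\mapsto x\cdot\theta$ vanishes on $D^0$, so on $D$ it equals $\beta(\,\cdot\,,x')$ for some $x'$. If
$(x',y')\in\cK$, then $y'-\theta$ annihilates $D$ and so lies in $\cK$. Thus $(x',\theta)\in\cK$.
\end{proof}

\begin{definition}\label{def:e}
For $p=2$ put $e(A)=\inv(\delta_N(P)\cup\theta)\in\F_2$, where $P\in A_1(F)$ is any point with $\delta_M(P)=\theta$.
\end{definition}

Changing $P$ changes $\delta_N(P)$ by an element of $D^0$, which is orthogonal to $\theta$.

\begin{proposition}\label{prop:ord}
Let $A$ be ordinary. Then $s_m(A)\equiv z(A)+e(A)\pmod2$ for every admissible $m$.
\end{proposition}

\begin{proof}
If $p$ is odd, $\beta$ is symplectic on $D/D^0$, so $z(A_1)\equiv z(A)$ by \eqref{eq:DD}. Applying this to each $A_m$ and
using \eqref{eq:z} gives the claim.

Let $p=2$. By Lemma~\ref{lem:char}, $x'=\delta_N(P)$ is a characteristic vector: $\beta(x,x)=\beta(x,x')$ for all $x$. A
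non-degenerate symmetric space over $\F_2$ is an orthogonal sum of lines and hyperbolic planes, so its dimension is
congruent to the square of its characteristic vector. Hence
\begin{equation}\label{eq:ze}
z(A_1)-z(A)\equiv\beta(x',x')=e(A)\pmod2 .
\end{equation}
For $m\geq1$ the torsor $\cT(A_m)$ is trivial by Lemma~\ref{lem:theta}, so $e(A_m)=0$. Therefore
$z(A_m)\equiv z(A)+e(A)$ for $m\geq1$, and the factor $|H|^{2^m}$ in \eqref{eq:z} is a square.
\end{proof}

\begin{lemma}\label{lem:elliptic}
If $p=2$ and $A\colon y^2+xy=x^3+a_2x^2+b$, then $e(A)=[a_2,b)_F$.
\end{lemma}

\begin{proof}
Use the model $y^2+xy=x^3+a_2x^2+b^2$ of $A_1$, with its point $P_0=(0,b)$ of order $2$. By Kramer's description of the
Kummer maps \cite[\S1]{Kr} (see also \cite{Sh}), $\delta(P_0)=([a_2],[b])$, and for $P=(x,y)\neq O,P_0$
\[
\delta_N(P)=[b^2/x^2]=[b/x],\qquad\delta_M(P)=[x].
\]
As $[u,u)_F=0$ for all $u\in F^\times$, we have $[b/x,x)_F=[b/x,b)_F$. So $\delta_N(P_0)$ is a characteristic vector of
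$\beta$, and its square is $[a_2,b)_F$.
\end{proof}

\subsection{Moduli}\label{subsec:moduli}
Now let $A$ be arbitrary. Fix an odd prime $\ell\nmid p\deg\lambda$. Let $\mathcal M$ be the fine moduli scheme over
$\F_p$ of abelian varieties $B$ of dimension $g$ with a polarisation of degree $\deg\lambda$ and a basis of $B[\ell]$. It
is quasi-projective, it is smooth because $p\nmid\deg\lambda$ \cite[Thm.~2.4.1]{Oo}, and its ordinary locus is dense
\cite{NO}.

Put $L=F(A[\ell])$ and $G=\Gal(L/F)$. A basis of $A[\ell](L)$ gives a point $y\in\mathcal M(L)$ and a homomorphism
$\varrho\colon G\to\mathrm{GL}_{2g}(\F_\ell)$. Let $S$ be the twist of $\mathcal M_F$ by $\varrho$. It is a smooth
$F$-variety, classifying polarised $B$ with an isomorphism $B[\ell]\simeq A[\ell]$, and
\begin{equation}\label{eq:S}
S(F)=\{x\in\mathcal M(L):\ \sigma x=x\cdot\varrho(\sigma)\text{ for all }\sigma\in G\}
\end{equation}
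is a closed subspace of $\mathcal M(L)$ containing $y$. Lemma~\ref{lem:const}, applied to the Frobenius twists of the
universal abelian scheme, shows that each $s_m$ is a locally constant function on $S(F)$. Since $S$ is smooth, the
ordinary points are dense in $S(F)$. Proposition~\ref{prop:ord} now gives the following.

\begin{proposition}\label{prop:indep}
For every $A$ with a polarisation of degree prime to $p$, the class $s(A):=s_m(A)$ is the same for all admissible $m$. In
particular $s(A_m)=s(A)$ for all $m\geq0$.\qed
\end{proposition}

Theorem~\ref{thm:main} is thus the assertion that $w(A/F)=(-1)^{s(A)}$.

\section{Potentially good reduction}\label{sec:good}
Write $F=k((t))$.

\subsection{Tame reduction}

\begin{proposition}\label{prop:tame}
If $A$ has good reduction over a tamely ramified extension of $F$, then $w(A/F)=(-1)^{s(A)}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the periods.} Choose $e$ prime to $p$ such that $A$ extends to an abelian scheme $\cA'$ over the integers of
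$F^{\mathrm{nr}}(t^{1/e})$, and let $I$ be the cyclic Galois group of this field over $F^{\mathrm{nr}}$. The groups
$\Phi(A_m)$ are killed by $e$ \cite[Thm.~1]{ELL}, so the Tamagawa numbers are prime to $p$. Over $F^{\mathrm{nr}}$ the
Lie algebra of the N\'eron model of $A$ is $\Lie(\cA')^I$ \cite[Thm.~4.2]{Ed}, and likewise for $A_m$.

Choose an eigenbasis $\partial_1,\dots,\partial_g$ of $\Lie(\cA')$, and $j_i\in[0,1)\cap\frac1e\Z$ such that
$t^{j_i}\partial_i$ is invariant. Then the $t^{j_i}\partial_i$ are a N\'eron basis for $A$. Their $m$-th twists are
$t^{p^mj_i}(\partial_i)_m$, whereas a N\'eron basis for $A_m$ consists of the
$t^{p^mj_i-\lfloor p^mj_i\rfloor}(\partial_i)_m$. Let $J$ be the multiset of the $j_i$ modulo $\Z$. By \eqref{eq:period},
\[
s(A)\equiv f\sum_{j\in J}h(j),\qquad h(j):=\lfloor p^2j\rfloor-\lfloor pj\rfloor\bmod2 .
\]
The function $h$ is well defined on $\Z_{(p)}/\Z$, and $h(-j)=h(j)$.

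\emph{Step 2: half-systems.} A generator of $I$ acts on the special fibre $\bar A$ of $\cA'$ with a characteristic
polynomial in $\Z[x]$. Let $E\subset\Z_{(p)}/\Z$ be the multiset of the $2g$ exponents $j$ of its roots $\exp(2\pi ij)$. It
is stable under multiplication by integers prime to $e$; in particular identifications of roots of unity do not matter
below. Since $\lambda$ is \'etale, the two graded pieces of $H^1_{\mathrm{dR}}(\bar A)$ are $\Lie(\bar A)$ and its dual, as
representations of $I$. Hence $E=J\sqcup(-J)$. Call any multiset with this property a \emph{half-system}.

As $h$ is even, $\sum_{j\in J}h(j)$ is the same for all half-systems $J$. If $J$ is a half-system, so is $p^iJ$. Summing
over $0\leq i<f$ we find, for every half-system $J$,
\[
s(A)\equiv\sum_{j\in J}\bigl(\lfloor pqj\rfloor-\lfloor pj\rfloor\bigr)\pmod2 .
\]
A \emph{string} $j,qj,\dots,q^{d-1}j$ contained in $J$ contributes
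\begin{equation}\label{eq:string}
\lfloor pq^dj\rfloor-\lfloor pj\rfloor .
\end{equation}

\emph{Step 3: the root number.} The symplectic representation of the Weil group attached to $A$ is a direct sum of
representations $\rho\oplus\rho^\vee$ with $\rho$ irreducible, and of irreducible symplectic representations. An
irreducible tame representation of dimension $d$ is induced from a tame character $\chi$ of the unramified extension
$F_{[d]}$ of degree $d$. Let $k_d$ be the residue field of $F_{[d]}$, and $[\,\cdot\,]$ an embedding of $\bar k^\times$ in
$\mathbb C^\times$. If $\chi(x)=[x]^{j(q^d-1)}$ on $k_d^\times$, the exponents of the induced representation are
$j,qj,\dots,q^{d-1}j$. To each summand we attach a string consisting of half of its exponents, and we show that the root
number of the summand is $-1$ to the power \eqref{eq:string}. The union of the strings is a half-system, so this will
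finish the proof.

For $\rho\oplus\rho^\vee$ take the exponents of $\rho$, and put $a=j(q^d-1)\in\Z$. Then \eqref{eq:string} equals $pa$. By
Fact~\ref{fact:w}(a) the root number is $\chi(-1)=[-1]^a=(-1)^{pa}$.

Let $\rho$ be irreducible symplectic of dimension $2d$, and put $Q=q^d$. Then $\chi^{-1}$ is the conjugate of $\chi$ by an
element of order at most $2$ of $\Gal(F_{[2d]}/F)$. This element is not trivial, as otherwise $\chi^2=1$ and $\rho$ is
orthogonal. So $\chi$ is trivial on the norms from $F_{[2d]}$ to $F_{[d]}$. It is not trivial on $F_{[d]}^\times$, again
because $\rho$ would be orthogonal. Thus $\chi(t)=-1$ and $\chi$ is trivial on $k_d^\times$, so $j=a/(Q+1)$ with
$a\in\Z$; and $j\notin\Z$ by irreducibility. Take the string $j,\dots,q^{d-1}j$. Since $Qj=a-j$, the other exponents are
its negatives, and \eqref{eq:string} equals $pa-1-2\lfloor pj\rfloor$.

Split the Gauss sum of Fact~\ref{fact:w}(c) over $k_{2d}$ into cosets of $k_d^\times$, as in \cite{FQ}. The coset of $x$
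contributes $(Q-1)\chi(x)^{-1}$ if $x$ has trace zero to $k_d$, and $-\chi(x)^{-1}$ otherwise. The sum is therefore
$Q\chi(x_0)^{-1}$, where $x_0^{Q-1}=-1$. Hence $w(\rho)=-[-1]^a=(-1)^{pa-1}$, as required.
\end{proof}

\subsection{Isotrivial abelian varieties}\label{subsec:iso}
Let $L/F$ be a finite Galois extension with group $G$, and regard its residue field $k_L$ as a subfield of $L$. Let
$\bar A$ be an abelian variety over $k_L$ with a polarisation of degree prime to $p$. Suppose given an action of $G$ on
$\bar A$ which covers the action on $k_L$ and preserves the polarisation. Galois descent for the diagonal action gives a
polarised abelian variety
\begin{equation}\label{eq:flat}
A^\flat=(\bar A\otimes_{k_L}L)/G
\end{equation}
over $F$. We treat these varieties with the following global results.

\begin{fact}[Katz--Gabber {\cite[Thm.~1.4.1]{Ka}}]\label{fact:KG}
Let $K=k(t)$. There is a Galois extension $\tilde L/K$ with group $G$, containing $k_L$, with
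$\tilde L\otimes_KF=L$, which is unramified outside $\{0,\infty\}$ and tamely ramified at $\infty$.
\end{fact}

\begin{fact}\label{fact:BSD}
Let $B$ be an abelian variety over a global function field $K$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $B$ is constant, then $\Sha(B)$ is finite \cite{Mi68}.
\item If $\Sha(B)$ is finite, then $\rk B(K)=\ord_{s=1}L(B,s)$, and the leading coefficient at $s=1$ of the $L$-function
without the Euler factors in $\Sigma$ is
\[
C\cdot\frac{|\Sha(B)|\Reg(B)}{|B(K)_{\mathrm{tors}}|\,|B^\vee(K)_{\mathrm{tors}}|}\prod_{u\in\Sigma}\Omega(B/K_u,\omega).
\]
Here $\Sigma$ is any finite set of places outside which $B$ has good reduction and $\omega$ is a N\'eron differential,
and $C>0$ depends only on $K$ and $\dim B$ \cite{KT}.
\item $(-1)^{\ord_{s=1}L(B,s)}=\prod_uw(B/K_u)$ \cite{De1,La}.
\end{enumerate}
\end{fact}

\begin{proposition}\label{prop:iso}
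For $A^\flat$ as in \eqref{eq:flat}, $w(A^\flat/F)=(-1)^{s(A^\flat)}$.
\end{proposition}

\begin{proof}
Let $B=(\bar A\otimes_{k_L}\tilde L)/G$, an abelian variety over $K=k(t)$ with a polarisation $\lambda$ of degree prime to
$p$. At the place $0$ it is $A^\flat$, and at every other place it satisfies the hypothesis of
Proposition~\ref{prop:tame}. Each $B_m$ is constant over $\tilde L$, and $H^1(G,B_m(\tilde L))$ is finite, so $\Sha(B_m)$
is finite.

Apply Fact~\ref{fact:BSD}(b) to $(B_1,\omega_1)$ and $(B_2,\omega_2)$ with the same set $\Sigma\ni0$. The $L$-functions
agree, and we compare the other terms. The $p$-parts of $|\Sha(B_1)|$ and $|\Sha(B_2)|$ are squares by
Corollary~\ref{cor:square}. The $p$-parts of the denominators are squares because $\lambda$ has degree prime to $p$. Up to
a factor which is an integer prime to $p$, $\Reg(B_m)$ is the discriminant of the form $\langle P,\lambda_mP'\rangle$ on
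$B_m(K)$ modulo torsion, where $\langle\ ,\ \rangle$ is the height pairing. Frobenius multiplies this form by $p$ and has
an image of finite index. Hence $\Reg(B_2)/\Reg(B_1)$ is a rational number whose $p$-adic valuation is congruent to
$\rk B(K)$ modulo $2$. Altogether
\[
\sum_{u\in\Sigma}s(B/K_u)\equiv\rk B(K)\pmod2,\qquad\text{so}\qquad\prod_{u\in\Sigma}(-1)^{s(B/K_u)}=\prod_{u\in\Sigma}w(B/K_u).
\]
The factors at $u\neq0$ agree by Proposition~\ref{prop:tame}. So the factors at $0$ agree.
\end{proof}

\subsection{The limit of the Frobenius twists}

\begin{proposition}\label{prop:good}
If $A$ has potentially good reduction, then $w(A/F)=(-1)^{s(A)}$.
\end{proposition}

\begin{proof}
We use the notation of \S\ref{subsec:moduli}. By \cite[\S2]{ST}, $A$ extends to an abelian scheme over
$\cO_L=k_L[[u]]$, so $y\in\mathcal M(\cO_L)$. Let $\bar A$ be the special fibre, with its semilinear action of $G$, and let
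$\bar y\in\mathcal M(k_L)\subset\mathcal M(\cO_L)$ be the corresponding point.

Through $\Fr^m\colon A[\ell]\simeq A_m[\ell]$ the twist $A_m$ defines a point $y_m\in S(F)$. In an affine chart of
$\mathcal M$ over $\F_p$, its coordinates are the $p^m$-th powers of those of $y$. Let $m\to\infty$ through multiples of
$[k_L:\F_p]$. Then $y_m\to\bar y$ in $\mathcal M(L)$, so $\bar y\in S(F)$ by \eqref{eq:S}.

The relations $\sigma\bar y=\bar y\cdot\varrho(\sigma)$ are the reductions of those for $y$. As level structures are
rigid, the descent datum they define on $\bar A\otimes_{k_L}L$ is the diagonal action of $G$. So the abelian variety over
$F$ given by $\bar y$ is $A^\flat$. Since $s$ is locally constant on $S(F)$, Proposition~\ref{prop:indep} gives
$s(A)=s(A_m)=s(A^\flat)$ for suitable large $m$. The Tate modules of $A$ and of $A^\flat$ are both that of $\bar A$, with
the Galois group acting through its actions on $\bar A$ and on $\bar k$. So $w(A/F)=w(A^\flat/F)$, and
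Proposition~\ref{prop:iso} applies.
\end{proof}

\section{Toric reduction}\label{sec:toric}
In this section $F=F_0\subset F_1\subset\cdots$ is one of the following towers: $F_n=F^{1/p^n}$ in characteristic $p$, or
the tower of Theorem~\ref{thm:padic}. In the first case the isomorphism $F_n\to F$, $x\mapsto x^{p^n}$, gives
$\Omega(A/F_n,\omega)=\Omega_n$.

\begin{fact}[rigid uniformisation; {\cite[\S1]{BX}}, {\cite[II]{FC}}]\label{fact:unif}
There are exact sequences
\[
0\to T\to R\to B\to0,\qquad0\to\Lambda\to R\to A\to0
\]
of algebraic, respectively rigid analytic, groups over $F$, compatible with finite extensions of $F$. Here $T$ is a torus,
$\Lambda$ is an \'etale lattice, and $B$ is an abelian variety with potentially good reduction. The valuation map of $T$
extends to a Galois-equivariant homomorphism $\val\colon R(\bar F)\to X_*(T)\otimes\Q$. It has compact kernel on the points
over each finite extension, and it induces $\Lambda\otimes\Q\simeq X_*(T)\otimes\Q$. The polarisation $\lambda$ induces a
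polarisation of $B$ whose degree divides $\deg\lambda$.
\end{fact}

Let $r=\rk\Lambda(F)$, and let $\kappa$ be the determinant of the Galois action on $X_*(T)$, viewed as a character of
$F^\times$. The Weil--Deligne representation of $A$ is the sum of that of $B$ and of $X_*(T)\otimes\mathrm{sp}(2)$, and
therefore \cite{Ro,Sa}
\begin{equation}\label{eq:wtoric}
w(A/F)=(-1)^r\,\kappa(-1)\,w(B/F).
\end{equation}

Let $L/F$ be a finite Galois extension splitting $T$ and $\Lambda$, with group $G$. In the second tower we replace $F$ by
a layer, so that $L$ is linearly disjoint from all $F_n$; in the first this is automatic. Write the pull-back of $\omega$
to $R$ as $\omega_T\wedge\omega_B$. For a uniformiser $\pi_n$ of $F_n$ put
\[
\Xi_n=\{\nu(\pi_n):\nu\in X_*(T)^G\},\qquad\Omega(T/F_n,\omega_T)=\vol\bigl(T(F_n)/\Xi_n\bigr).
\]
The volume of the quotient by a subgroup on which $\val$ is injective depends only on the image of the subgroup under
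$\val$. In particular the choice of $\pi_n$ does not matter.

\begin{proposition}\label{prop:product}
There is $C>0$ such that for all sufficiently large $n$
\[
\Omega(A/F_n,\omega)=C\,p^{nr}\,\Omega(T/F_n,\omega_T)\,\Omega(B/F_n,\omega_B).
\]
\end{proposition}

\begin{proof}
The index of $R(F_n)/\Lambda^G$ in $A(F_n)$ is the order of the kernel of $H^1(F_n,\Lambda)\to H^1(F_n,R)$. These kernels
form an increasing chain in the finite group $H^1(F_n,\Lambda)=H^1(G,\Lambda)$, so the index is eventually constant.

Next, $\vol(R(F_n)/\Lambda^G)/\vol(R(F_n)/\Xi_n)$ is the ratio of the covolumes of the lattices $\val\Lambda^G$ and
$\val\Xi_n=p^{-n}X_*(T)^G$. This is a constant times $p^{nr}$.

Finally, integration along the fibres gives
\[
\vol\bigl(R(F_n)/\Xi_n\bigr)=\Omega(T/F_n,\omega_T)\,\Omega(B/F_n,\omega_B)/i_n,
\]
where $i_n$ is the order of the image of $B(F_n)\to H^1(F_n,T)$. The extension $R$ is classified by a homomorphism
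$X^*(T)\to B^\vee$. Under local duality for tori and abelian varieties \cite[I, Cors.~2.4, 3.4; III, Thm.~7.8]{Mi}, the
map $B(F_n)\to H^1(F_n,T)$ is dual, up to sign, to the induced map $H^1(F_n,X^*(T))\to H^1(F_n,B^\vee)$. So $i_n$ is the
index of the kernel of the latter map in the finite group $H^1(G,X^*(T))$. These kernels increase with $n$, and $i_n$ is
eventually constant.
\end{proof}

\begin{lemma}\label{lem:torus}
For the tower $F_n=F^{1/p^n}$ and $n\geq1$,
\[
(-1)^{\ord_p(\Omega(T/F_n,\omega_T)/\Omega(T/F_{n+1},\omega_T))}=\kappa(-1).
\]
\end{lemma}

\begin{proof}
View the two volumes as those of the twists $T_n$ and $T_{n+1}$ over $F$. The Verschiebung of a torus is an isomorphism.
So the ratio is $|H_T|^{p^n}$, where $V^*\omega_T=H_T(\omega_T)_1$. If $p=2$ this is a square, and $\kappa(-1)=1$.

Let $p$ be odd, and let $F(\sqrt d)$ be the extension cut out by $\kappa$. The parity in question does not depend on
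$\omega_T$, so we may take $\omega_T=\sqrt d\,\bigwedge_i\operatorname{dlog}\chi_i$ for a basis $(\chi_i)$ of $X^*(T)$.
Then $H_T=d^{(1-p)/2}$, and the left-hand side is
$(-1)^{f\,v(d)(p-1)/2}=(-1)^{v(d)(q-1)/2}$. This is the Hilbert symbol $(d,-1)=\kappa(-1)$.
\end{proof}

\begin{proofof}{Theorem~\ref{thm:main}}
By Proposition~\ref{prop:indep} we may compute $s(A)$ with $m$ as large as we please. Proposition~\ref{prop:product} and
Lemma~\ref{lem:torus} then give $(-1)^{s(A)}=(-1)^r\kappa(-1)(-1)^{s(B)}$. This equals $w(A/F)$ by
Proposition~\ref{prop:good} and \eqref{eq:wtoric}.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:V}}
Combine Theorem~\ref{thm:main} with Proposition~\ref{prop:ord}. For an elliptic curve in characteristic $2$ the kernel of
$V$ is $\Z/2$, so $z(A)=\dim D(A)-1$, and Lemma~\ref{lem:elliptic} computes $e(A)$.
\end{proofof}

\section{\texorpdfstring{$p$}{p}-adic fields}\label{sec:padic}

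\subsection{Periods depend only on truncations}
Let $F$ be any non-archimedean local field, $\pi$ a uniformiser, and $L/F$ a finite Galois extension with group $G$. Choose
$h\geq1$ such that $\pi^h$ lies in the different. We consider two kinds of smooth group schemes $\cG$ over $\cO_L$ with a
semilinear action of $G$. The first is the model of an abelian variety over $F$ with good reduction over $L$; here put
$\Xi=0$. The second is the N\'eron model, locally of finite type, of a torus $T$ over $F$ split by $L$; here
$\cG(\cO_L)=X_*(T)\otimes L^\times$, and we put $\Xi=\{\nu(\pi):\nu\in X_*(T)^G\}$.

In both cases let $\Omega$ be the volume of $\cG(\cO_L)^G/\Xi$ for an invariant form $\omega$ over $F$. Let $\omega_L$
generate the invariant forms of top degree on $\cG$, and extend $|\cdot|$ from $F$ to $L$. Then
$\Omega^\natural=\Omega/|\omega/\omega_L|$ does not depend on $\omega$. Put $\fg=\Lie\cG$, of rank $g$.

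\begin{lemma}\label{lem:cong}
The number $\Omega^\natural$ is determined by the ring $\cO_L/\pi^{3h+1}$ with its element $\pi$, the groups
$\cG(\cO_L/\pi^i)$ for $i\leq3h+1$ with their transition maps and the image of $\Xi$, and the module
$\fg/\pi^{3h+1}\fg$, all with their actions of $G$.
\end{lemma}

\begin{proof}
Let $(x_i)$ be a basis of $\cO_L$ over $\cO_F$ and $(x_i^*)$ the dual basis for the trace, so that
$\pi^hx_i^*\in\cO_L$. Then $\pi^h=\Tr(\pi^hx_1^*x_1)$ is a trace from $\cO_L$, so it kills $H^1(G,-)$ on semilinear
$\cO_L$-modules. The identity $\xi=\sum_ix_i^*\Tr(x_i\xi)$ shows that $\cO_L\fg^G\supseteq\pi^h\fg$. Let $U_i$ be the
kernel of the surjection $\cG(\cO_L)\to\cG(\cO_L/\pi^i)$. For $i\leq i'\leq2i$ there is an equivariant isomorphism
$U_i/U_{i'}\simeq\pi^i\fg/\pi^{i'}\fg$.

We claim that for $i>2h$
\begin{equation}\label{eq:hensel}
\cG(\cO_L)^G\ \text{ and }\ \bigl(\cG(\cO_L)/U_{i+h}\bigr)^G\ \text{ have the same image in }\ \cG(\cO_L)/U_i .
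\end{equation}
Let $x$ be invariant modulo $U_{i+h}$, and consider the cocycle $\sigma x-x$ in $U_{i+h}/U_{2i}$. The map
$U_{i+h}/U_{2i}\to U_i/U_{2i-h}$ is isomorphic to multiplication by $\pi^h$ on $\pi^i\fg/\pi^{2i-h}\fg$, so it kills the
class of this cocycle. Hence $x$ can be changed by an element of $U_i$ so as to be invariant modulo
$U_{2i-h}\subseteq U_{i+1+h}$. Iterating and passing to the limit proves \eqref{eq:hensel}. The same argument applies to
the additive group $\fg$.

For $i>2h$, \eqref{eq:hensel} identifies $U_i^G/U_{i+1}^G$ with the image of $(U_i/U_{i+1+h})^G$ in $U_i/U_{i+1}$. As
$i+1+h\leq2i$, this group is the same for $\cG$ as for $\fg$, so it has order $q^g$. For very large $i$, a chart at the
identity defined over $F$ shows that $\vol(U_i^G)=\vol(\pi^i\fg^G)$. This equality therefore holds for all $i>2h$. Taking
$i=2h+1$ we obtain
\[
\Omega^\natural=\bigl[\cG(\cO_L)^G:\Xi+U_i^G\bigr]\cdot q^{-gi}\cdot q^{-\operatorname{length}_{\cO_L}(\fg/\cO_L\fg^G)/e_{L/F}} .
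\]
By \eqref{eq:hensel} for $\cG$ and for $\fg$, and because $\cO_L\fg^G\supseteq\pi^i\fg$, the right-hand side is
determined by the data in the statement.
\end{proof}

\subsection{The field of norms}
Let $F$ and $F_n$ be as in Theorem~\ref{thm:padic}, and let $L/F$ be finite Galois. Put $L_n=LF_n$. After replacing $F$ by
a layer and $L$ by the corresponding compositum, the $L_n$ are the layers of a totally ramified $\Z_p$-extension of $L$,
and $\Gal(L_n/F_n)=G$ for all $n$.

\begin{fact}[Fontaine--Wintenberger {\cite[\S\S2, 3]{Wi}}]\label{fact:norms}
The inverse limits $F^\flat\subseteq L^\flat$ of the $F_n$ and the $L_n$ under the norm maps are local fields of
characteristic $p$, and $L^\flat/F^\flat$ is Galois with group $G$. The projection $\mathrm{pr}_n\colon L^\flat\to L_n$ is
multiplicative and $G$-equivariant, and preserves normalised valuations. Let $t$ be a uniformiser of $F^\flat$ and
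$\pi_n=\mathrm{pr}_n(t)$. For every $i$ and all sufficiently large $n$, the projection induces a ring isomorphism
$\cO_{L^\flat}/t^i\simeq\cO_{L_n}/\pi_n^i$, which restricts to $\cO_{F^\flat}/t^i\simeq\cO_{F_n}/\pi_n^i$. On residue fields
$\mathrm{pr}_{n+1}^p=\mathrm{pr}_n$.
\end{fact}

In particular $L_n/F_n$ and $L^\flat/F^\flat$ have the same ramification filtration for large $n$.

\begin{fact}[Deligne {\cite[\S3, Prop.~3.7.1]{De2}}]\label{fact:close}
An isomorphism $\cO_{F^\flat}/t^{i+1}\simeq\cO_{F_n}/\pi_n^{i+1}$ identifies the quotients of the two Weil groups by their
$i$-th upper ramification subgroups. Extensions whose truncated rings of integers are isomorphic over the given
isomorphism correspond to each other. Corresponding representations have the same local constants, for corresponding
additive characters.
\end{fact}

\begin{proofof}{Theorem~\ref{thm:padic}}
\emph{Potentially good reduction.} Choose $L$ so that $A$ extends to an abelian scheme $\cA$ over $\cO_L$, with special
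fibre $\bar A$. Identify $k_L$ with the constant field of $L^\flat$ by $\mathrm{pr}_0$, and put
$A^\flat=(\bar A\otimes_{k_L}L^\flat)/G$, an abelian variety over $F^\flat$. Choose one $h$ that serves in
Lemma~\ref{lem:cong} for $L^\flat/F^\flat$ and for all $L_n/F_n$ with $n$ large.

For large $n$ the map $\cO_L\to\cO_{L_n}/\pi_n^{3h+1}$ factors through $k_L$. So the base change of $\cA$ to this ring is
that of $\bar A$, with the diagonal action of $G$. On the constant field $\mathrm{pr}_n$ is $x\mapsto x^{1/p^n}$. Hence
Fact~\ref{fact:norms} identifies this base change with $\bar A_n\otimes_{k_L}\cO_{L^\flat}/t^{3h+1}$, which is the
truncation of the model of the twist $A^\flat_n$. By Lemma~\ref{lem:cong}, $A/F_n$ and $A^\flat_n/F^\flat$ have the same
$\Omega^\natural$.

Choose a form $\omega^\flat$ on $A^\flat$. Let $\alpha,\alpha^\flat\in\Q$ be the valuations of $\omega/\omega_L$ and
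$\omega^\flat/\omega_{L^\flat}$, normalised on $F$ and on $F^\flat$. We have shown that there is $n_0$ with
\[
\Omega(A/F_n,\omega)=\Omega(A^\flat_n/F^\flat,\omega^\flat_n)\cdot p^{fp^n(\alpha^\flat-\alpha)}\qquad(n\geq n_0).
\]
Both periods are rational, so $fp^{n_0}(\alpha^\flat-\alpha)$ is an integer. Then $f(p^{n+1}-p^n)(\alpha^\flat-\alpha)$ is
even for $n>n_0$. For such $n$, Theorem~\ref{thm:main} shows that the right-hand side of Theorem~\ref{thm:padic} is
$w(A^\flat/F^\flat)$.

The Weil groups of $F_n$ and $F^\flat$ both map onto the group of pairs $(\sigma,i)\in G\times\Z$ such that $\sigma$
induces $x\mapsto x^{q^i}$ on $k_L$. They act on the Tate modules of $A$ and $A^\flat$ through the action of this group on
$\bar A(\bar k)$. For large $n$ the two quotient maps correspond under Fact~\ref{fact:close}, by Fact~\ref{fact:norms}. So
$w(A/F_n)=w(A^\flat/F^\flat)$, and the theorem holds for $A$.

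\emph{The general case.} We use the notation of \S\ref{sec:toric}. Let $T^\flat$ be the torus over $F^\flat$ with the same
$G$-lattice as $T$, and $\kappa^\flat$ its determinant character. For large $n$, $\mathrm{pr}_n$ induces an isomorphism
\[
L^{\flat\times}/(1+t^{3h+1}\cO_{L^\flat})\simeq L_n^\times/(1+\pi_n^{3h+1}\cO_{L_n})
\]
sending $t$ to $\pi_n$. So Lemma~\ref{lem:cong} applies to $T/F_n$ and $T^\flat_n/F^\flat$. The preceding argument, with
Lemma~\ref{lem:torus} in place of Theorem~\ref{thm:main}, gives
\[
(-1)^{\ord_p(\Omega(T/F_n,\omega_T)/\Omega(T/F_{n+1},\omega_T))}=\kappa^\flat(-1)
\]
for large $n$. Let $\kappa_n=\kappa\circ\operatorname{N}_{F_n/F}$ be the determinant character over $F_n$. We have
$\kappa^\flat(-1)=\kappa_n(-1)$ for $n\geq1$. Indeed, for $p=2$ both sides are $1$; for odd $p$ both are $(-1)^{(q-1)/2}$
if $\kappa$ is ramified and $1$ if it is not. The theorem now follows from Proposition~\ref{prop:product}, the case of $B$,
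and \eqref{eq:wtoric} over $F_n$. Its last assertion is Fact~\ref{fact:w}(d).
\end{proofof}

\section{Conductors and examples}\label{sec:examples}

\subsection{Proof of Corollary~\ref{cor:cond}}
\begin{proof}
(a) Neither side changes under unramified extension, so we may assume that $\Phi(A)$ and $\Phi(A_1)$ are constant. Let
$F'/F$ be unramified quadratic. The order of its residue field is a square. So over $F'$ the class
$s_0(A/F')=\ord_p(\Omega_0/\Omega_1)\bmod2$ does not depend on $\omega$, even if $p=2$, and by \eqref{eq:period} it is the
right-hand side of (a). As $w(A/F')=(-1)^{a(A)}$, Theorem~\ref{thm:main} gives the result for odd $p$.

For $p=2$ it remains to see that $s_0(A/F')=s_1(A/F')$. If $A$ is ordinary, the difference is $e(A/F')$ by \eqref{eq:z}
and \eqref{eq:ze}. This is the invariant of the restriction to $F'$ of a Brauer class of $F$ killed by $2$, so it vanishes.
Both sides are locally constant on $S(F)$, and the ordinary points are dense.

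(b) Apply Theorem~\ref{thm:padic} to the tower $F'F_n$, and use $w(A/F')=(-1)^{a(A)}$. The inertia invariants in
$H^1(A,\Q_\ell)$ stabilise in the tower, hence so do the local $L$-factors. By \eqref{eq:period} the ratio of consecutive
periods is then the ratio of the Tamagawa numbers times a power of $q^2$.
\end{proof}

\subsection{Elliptic curves}
Let $F$ have characteristic $p\geq5$ and let $A$ be an elliptic curve with potentially good reduction. The Tamagawa
numbers are prime to $p$ and $\gamma_0=\lfloor p\,v(\Delta_{\min})/12\rfloor$. So \eqref{eq:neron} is equivalent to the
formula $w=(-1)^{\lfloor q\,v(\Delta_{\min})/12\rfloor}$, which is Rohrlich's \cite{Ro2}.

For a wild example let $F=\F_2((t))$ and $A\colon y^2+xy=x^3+t^{-1}$. Tate's algorithm shows that $A_0,\dots,A_3$ have
types $\mathrm{II}^*,\mathrm{III}^*,\mathrm I_1^*,\mathrm{III}$ and Tamagawa numbers $1,2,4,2$, and that each has the
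N\'eron differential $t^{-1}dx/x$. For $\omega=dx/x$ we get $\Omega_1/\Omega_2=1/2$ and $\Omega_2/\Omega_3=2$. Either ratio
gives $w(A/F)=-1$, the value found in \cite{Sh} from an $L$-function.

\subsection{A wild example of genus \texorpdfstring{$(p-1)/2$}{(p-1)/2}}
Let $p$ be odd, $\pi$ a uniformiser of $F$, and $A$ the Jacobian of $y^2=x^p-\pi x-\pi$. The polynomial is Eisenstein and
its discriminant has valuation $p$. So the permutation representation on its roots has Swan conductor $1$, and the same
holds for $A[2]$ and for $A$. Wild inertia permutes the roots transitively, so it has no invariants in $A[2]$. Hence
$a(A)=(p-1)+1=p$ is odd. The equation defines a regular model with integral special fibre, so $\Phi(A)=0$
\cite[\S9.6]{BLR}.

If $F=k((t))$ and $\pi=t$, Corollary~\ref{cor:cond}(a) shows that the order of the component group of the Jacobian of
$y^2=x^p-t^px-t^p$ has odd $p$-adic valuation. No resolution of its wild singularity is needed. If $F$ is $p$-adic, part
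(b) shows that $\ord_pc(A/F'F_n)$ is eventually even and odd in turn.

\section{Further remarks}\label{sec:remarks}
\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item \emph{Limits in characteristic $0$.} Over a $2$-adic field Theorem~\ref{thm:padic} computes the root number over
the high layers, and we do not recover $w(A/F)$ from it. Lemma~\ref{lem:pol} is not available in characteristic $0$, so
there the hypothesis on the polarisation is a real restriction. It holds for Jacobians.
\item \emph{The global input.} The only global step is Proposition~\ref{prop:iso}. A purely local proof of
Theorem~\ref{thm:main} would therefore need to treat only the varieties \eqref{eq:flat}, that is, finite groups acting on
polarised abelian varieties over finite fields.
\end{enumerate}

\appendix
\section{The alternating property of the flat pairing}\label{app:alt}
That the Cassels--Tate pairing is alternating for a polarisation given by a rational line bundle is due to Tate; Poonen
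and Stoll \cite{PS} prove it for the homogeneous-space pairing over any global field. On $p$-primary parts in
characteristic $p$, non-degeneracy is proved for a pairing defined by flat cohomology, and \cite{Sh} points out that a
comparison of the two is missing from the literature. We therefore verify the alternating property for the flat pairing
itself. The argument is modelled on \cite{PS} and \cite{HS}.

Let $B$ be an abelian variety over a global function field $K$. Let $U$ be a small affine open subset of the curve of $K$
over which $B$ extends to an abelian scheme $\mathcal B$. We work on the flat site of $U$, where
$\mathcal Hom(\mathcal B^\vee,\Gm)=0$ and $\mathcal Ext^1(\mathcal B^\vee,\Gm)=\mathcal B$. A class
$a\in\Sha(B)\subseteq H^1(U,\mathcal B)$ thus defines a morphism $\epsilon(a)\colon\mathcal B^\vee\to\Gm[2]$ in the derived
category. A class $a'\in\Sha(B^\vee)$ lifts to $a'_c\in H^1_c(U,\mathcal B^\vee)$, and the flat pairing is
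\[
\langle a,a'\rangle=\epsilon(a)_*a'_c\in H^3_c(U,\Gm)=\Q/\Z .
\]
It does not depend on the lift, and on $p$-primary parts its kernels are the divisible subgroups
\cite[III, Thm.~9.4, Cor.~9.5]{Mi}, \cite{GA}.

\begin{proposition}\label{prop:alt}
If $\Theta$ is a line bundle on $B$, then $\langle a,\phi_\Theta a\rangle=0$ for all $a\in\Sha(B)$.
\end{proposition}

\begin{proof}
Let $\varpi\colon Z\to U$ be the torsor with class $a$. The complex $\tau_{\leq1}R\varpi_*\Gm$ gives a morphism
$d\colon\Pic_{Z/U}\to\Gm[2]$. Pull-back along a local section $x$ of $Z$ splits this complex. On
$\Pic^0_{Z/U}=\mathcal B^\vee$, the splittings given by $x+b$ and by $x$ differ by the extension
$\mathcal N\mapsto(x+b)^*\mathcal N\otimes x^*\mathcal N^{-1}$ of $\mathcal B^\vee$ by $\Gm$, which is the one attached to
$b$ by the Poincar\'e bundle. So the splittings over $\mathcal B^\vee$ form a torsor under
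$\mathcal Ext^1(\mathcal B^\vee,\Gm)$ isomorphic to $Z$. That is, $d$ restricts to $\pm\epsilon(a)$ on $\mathcal B^\vee$.

Extend $\Theta$ to $\mathcal B$. A local section $x$ identifies $Z$ with $\mathcal B$ and transports $\Theta$ to $Z$. This
defines a morphism $Z\to\Pic_{Z/U}$ which is equivariant for $-\phi_\Theta$. Hence $a'=\phi_\Theta a$ maps to zero in
$H^1(U,\Pic_{Z/U})$, and the image of $a'_c$ in $H^1_c(U,\Pic_{Z/U})$ comes from a family
$(\mathcal N_u)\in\bigoplus_{u\notin U}\Pic_{Z/U}(K_u)$. Therefore $\langle a,a'\rangle=\pm\sum_u\inv_ud(\mathcal N_u)$. But
$d$ vanishes over each $K_u$, because $Z(K_u)\neq\emptyset$.
\end{proof}

\begin{corollary}\label{cor:square}
Let $B$ have a polarisation $\lambda$ of degree prime to $p$, let $m\geq1$, and suppose that $\Sha(B_m)$ is finite. Then
the order of $\Sha(B_m)[p^\infty]$ is a square.
\end{corollary}

\begin{proof}
There is a line bundle $\Theta$ on $B_m$ such that $\phi_\Theta$ has degree prime to $p$: take $\cL_m$ if $p$ is odd, and
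use Lemma~\ref{lem:theta} if $p=2$. Then $\langle a,\phi_\Theta a'\rangle$ is a non-degenerate alternating form on
$\Sha(B_m)[p^\infty]$.
\end{proof}

\end{document}
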